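\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumitem}
\usepackage[centering,top=3cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{hypothesis}{Hypothesis H}
\theoremstyle{definition}
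\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\numberwithin{equation}{section}

\title[Limit Laws for Continued Fractions on Self-Similar Sets]{Total-Variation Limits and Almost-Sure Laws for Continued Fractions on Self-Similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We transfer the limit theory of continued fractions from Lebesgue measure to the middle-third Cantor measure, and to every non-atomic self-similar measure $\sigma$ generated by increasing contractions of the line. No separation condition is needed. We prove that a bounded function of the partial quotients with small rank across every cut has almost the same mean under $\sigma$ as under a smoothed version of $\sigma$, however many partial quotients it involves. This gives the Gauss--Kuzmin--L\'evy theorem for $\sigma$ with an exponential rate. It also shows that the multiset of the first $N$ partial quotients has asymptotically the same law, in total variation, under $\sigma$ and under the Gauss measure. Hence every limit theorem in distribution for symmetric functions of the partial quotients holds for $\sigma$, and we prove the same for almost-sure upper and lower limits. We also obtain a local limit theorem, and the law of the iterated logarithm for the denominators of the convergents.
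\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The metric theory of continued fractions describes the expansion
$$x=a_0+[a_1,a_2,\ldots]=a_0+\cfrac{1}{a_1+\cfrac{1}{a_2+\cdots}}$$
of a randomly chosen real number. Since the convergents $p_k/q_k$ are the best rational approximations of $x$, it gives a very precise account of how a typical number is approximated by rationals. In the classical theory, $x$ has an absolutely continuous law.

This paper asks how much of the theory survives when $x$ is drawn from a Cantor set. We first recall the statements in question, for $x$ uniform in $[0,1]$. Write $T^kx:=[a_{k+1},a_{k+2},\ldots]$ for the iterates of the Gauss map, and let $\gamma(\mathrm dx):=\mathrm dx/((1+x)\log2)$ be the Gauss measure on $[0,1]$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The probability that $T^nx\le t$ tends to $\log_2(1+t)$ exponentially fast. This is the answer of Kuzmin and L\'evy~\cite{Levy29} to a problem of Gauss.
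\item\label{C2} The number of $k\le N$ with $a_k>uN$ converges in distribution to a Poisson variable of mean $1/(u\log 2)$~\cite{Doeblin,IK}. In particular, $N^{-1}\max_{k\le N}a_k$ has a Fr\'echet limit~\cite{Galambos}.
\item\label{C3} The variable $N^{-1}\sum_{k\le N}a_k-\log_2N$ converges in distribution to a totally right-skewed $1$-stable law~\cite{Levy52}. For bounded $f$, the sums $\sum_{k\le N}f(a_k)$ satisfy a central limit theorem.
\item\label{C4} Almost surely, by theorems of Diamond--Vaaler~\cite{DV} and Philipp~\cite{Philipp},
$$\lim_{N\to\infty}\frac{\sum_{k\le N}a_k-\max_{k\le N}a_k}{N\log N}=\frac1{\log2}=\liminf_{N\to\infty}\frac{\log\log N}{N}\max_{k\le N}a_k .$$
\item\label{C5} By a theorem of Philipp--Stackelberg~\cite{PS}, there is $\ell_*\in(0,\infty)$ such that, almost surely,
$$\limsup_{N\to\infty}\frac{\left|\log q_N-\frac{\pi^2}{12\log2}N\right|}{\sqrt{N\log\log N}}=\ell_* .$$
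\end{enumerate}
The monograph~\cite{IK} contains many further results of this kind.

\subsection{Continued fractions on Cantor sets}

Mahler~\cite{Mahler} asked how well the irrational points of the middle-third Cantor set can be approximated by rationals. Kleinbock--Lindenstrauss--Weiss~\cite{KLW} asked whether Khintchine's theorem holds for natural measures on such sets. Einsiedler--Fishman--Shapira~\cite{EFS} proved that the expansion of a typical point of the Cantor set contains every finite word, and Simmons--Weiss~\cite{SW} showed that each word occurs with its Gauss frequency. Khintchine's theorem was obtained by Khalil--Luethi~\cite{KL} for certain self-similar measures of large dimension, and by B\'enard--He--Zhang~\cite{BHZ} for all self-similar measures on the line.

Much less is known about fluctuations. The closest results are those of Aggarwal--Ghosh~\cite{AG1,AG2}, which apply to self-similar measures with a common contraction ratio. They proved central limit theorems for the number of best approximations and for statistics of the approximation coefficients. They also counted the best approximations of denominator at most $e^N$ with an almost-sure error $\mathcal O(N^{1/2}(\log N)^{3/2+\e})$, and raised the prospect of further probabilistic limit theorems in Mahler's setting~\cite[\S1]{AG1}. These works leave open the finer laws \ref{C1}, \ref{C2}, \ref{C4}, \ref{C5}, the stable law in \ref{C3}, and local limit theorems.

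\subsection{Existing techniques}

The classical results rest on the spectral gap of the transfer operator of $T$ and on its perturbations~\cite{IK,AD,HH}. This approach starts from a density, and does not apply to a singular measure such as the Cantor measure.

The results on fractals use homogeneous dynamics instead. Following~\cite{SW}, one attaches to the self-similar system a random walk on the space of unimodular lattices. B\'enard--He--Zhang~\cite{BHZ} proved that this walk equidistributes exponentially fast. Aggarwal--Ghosh~\cite{AG2} deduced equidistribution at any fixed number of separated times, which suffices for the method of moments. Such estimates involve a bounded number of windows of the expansion. They do not control, for example, the parity of the number of ones among $a_1,\ldots,a_N$. The same difficulty is present in \ref{C1}, since locating the $n$-th partial quotient requires counting all the earlier ones.

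We combine the theorem of~\cite{BHZ} with two ideas from elsewhere. The first is that averaging over dilations smooths any measure of positive dimension. It goes back to Kaufman's proof of the projection theorem~\cite{Kaufman}, and was used by Hochman--Shmerkin~\cite{HS} and Hochman~\cite{Hochman} to prove normality of typical points of fractals. The second is the hybrid argument used by Nisan--Zuckerman~\cite{NZ} for computations with bounded memory. There, the source of randomness is replaced one block at a time, at a cost governed by the number of memory states.

\subsection{Brief statement of the main results}

Let $\sigma$ be a self-similar measure satisfying Hypothesis~H of Section~\ref{sec:setting}. Let $X$ be a point of law $\sigma$, with symbolic address $\omega$. We prove the following.
\begin{enumerate}[label=(R\arabic*)]
\item Theorem~\ref{thm:A} is a comparison principle. Let $X_n$ be obtained from $X$ by smoothing inside its piece of generation $n$. If a bounded function $\Phi$ of $\omega$ and of the partial quotients has small rank across every cut, then
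$$\E\,\Phi(\omega,X)=\E\,\Phi(\omega,X_n)+\mathcal O(e^{-cn}),$$
uniformly in the number of coordinates on which $\Phi$ depends.
\item Theorem~\ref{thm:B} gives $\sigma(T^nx\le t)=\log_2(1+t)+\mathcal O(e^{-cn})$.
\item Theorem~\ref{thm:C} shows that the laws of the multiset $\{a_1,\ldots,a_N\}$ under $\sigma$ and under $\gamma$ merge in total variation. This multiset is also asymptotically independent of the letter counts of $\omega$.
\item Theorem~\ref{thm:D} shows that every sequence of symmetric functions of $a_1,\ldots,a_N$ has the same almost-sure upper and lower limits under $\sigma$ as under Lebesgue measure.
\item Theorems~\ref{thm:E} and~\ref{thm:F} give the law of the iterated logarithm \ref{C5} and a local limit theorem under $\sigma$.
\end{enumerate}
In particular, all of \ref{C1}--\ref{C5} hold on the Cantor set. As far as we know, these six theorems are new for every singular self-similar measure. The independence statement in (R3) appears to be new even for Lebesgue measure, where it compares the decimal and continued fraction expansions of one number.

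Section~\ref{sec:setting} contains the precise statements, and Section~\ref{sec:examples} gives examples and two limitations. Section~\ref{sec:lattices} studies the position of a small piece of the fractal inside a continued fraction cylinder. Section~\ref{sec:smoothing} shows that, for most positions, refining the piece by one generation has little effect on a given function. Section~\ref{sec:comparison} combines these facts to prove Theorems~\ref{thm:A} and~\ref{thm:B}. Theorems~\ref{thm:C}--\ref{thm:E} are deduced in Section~\ref{sec:laws}, and Theorem~\ref{thm:F} in Section~\ref{sec:llt}.

\section{Setting and statements of the main results}\label{sec:setting}

\subsection{Setting and standing hypothesis}

Let $\A$ be a finite alphabet and let $\phi_i(s):=r_is+b_i$, $i\in\A$, be affine maps of $\R$. Let $\omega=(\omega_1,\omega_2,\ldots)$ be a random sequence in $\A$. The following is assumed throughout.

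\begin{hypothesis}\leavevmode
\begin{enumerate}[label=(H\arabic*)]
\item We have $0<r_i<1$ for every $i\in\A$.
\item The maps $\phi_i$ have no common fixed point.
\item The letters $\omega_j$ are independent and identically distributed, and each element of $\A$ has positive probability.
\end{enumerate}
\end{hypothesis}

Write $r_{\min}$ and $r_{\max}$ for the smallest and largest ratios, and set $\omega|n:=(\omega_1,\ldots,\omega_n)$. For $w\in\A^n$, define $r_w$ and $b_w$ by
$$\phi_w(s):=\phi_{w_1}\circ\cdots\circ\phi_{w_n}(s)=r_ws+b_w.$$
The \emph{self-similar measure} $\sigma$ is the law of $X:=\lim_{n\to\infty}\phi_{\omega|n}(0)$. By \cite[Proposition~2.2]{FL} (see also \cite[\S2.2]{BHZ}), there are $\alpha\in(0,1]$ and $C>0$ such that
\begin{equation}\label{eq:frostman}
\sigma([s-t,s+t])\le Ct^\alpha\quad\text{for all }s\in\R\text{ and }t>0.
\end{equation}
In particular, $X$ is almost surely irrational.

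Fix $D\ge1$ such that $J:=[-D,D]$ satisfies $\phi_i(J)\subset J$ for all $i$. Let $U$ be independent of $\omega$, with a smooth density supported in $J$. The \emph{smoothed points} are
$$X_n:=\phi_{\omega|n}(U),\qquad n\ge0.$$
Each $X_n$ has an absolutely continuous law. The points $X$ and $X_j$, $j\ge n$, all lie in the interval $\phi_{\omega|n}(J)$, whose length is at most $2Dr_{\max}^n$.

\begin{notation}
We write $\N=\{1,2,\ldots\}$ and $\mathbf e(t):=e^{2\pi it}$. A function on $\N^\N$ is also viewed as a $1$-periodic function of an irrational number $x$, through $(a_k(x))_{k\ge1}$. The letter $Z$ denotes a random variable of law $\gamma$, independent of $\omega$. We set $\|h\|_{\Lip}:=\|h\|_\infty+\Lip(h)$. Constants denoted by $C$ may change from line to line. Unless stated otherwise, they depend only on the system, on $D$ and on the law of $U$.
\end{notation}

\subsection{Main results}

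\subsubsection{A comparison principle for tests of small rank}

We measure the complexity of a function by how much it must remember about the first coordinates in order to process the remaining ones.

\begin{definition}
A \emph{test} is a function $\Phi:\A^\N\times\N^\N\to\mathbb C$ with $|\Phi|\le1$ which depends on finitely many coordinates. For words $w\in\A^m$ and $a\in\N^k$, its \emph{section} at $(w,a)$ is the test $\Phi_{w,a}(\omega,z):=\Phi(w\omega,az)$, where juxtaposition denotes concatenation. Set
$$\rk_{m,k}\Phi:=\dim\operatorname{span}\{\Phi_{w,a}:w\in\A^m,\ a\in\N^k\},\qquad R_c(\Phi):=\sup_{m,k\ge0}e^{-c(m+k)}\rk_{m,k}\Phi .$$
\end{definition}

Note that $R_c(\Phi)\ge1$ unless $\Phi=0$, and that $R_c(\Phi)$ is non-increasing in $c$.

\begin{maintheorem}\label{thm:A}
There exist $c,C>0$ such that, for every test $\Phi$ and every $n\ge0$,
$$\left|\E\,\Phi(\omega,X)-\E\,\Phi(\omega,X_n)\right|\le C\,R_c(\Phi)\,e^{-cn}.$$
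\end{maintheorem}

\subsubsection{The Gauss--Kuzmin--L\'evy theorem}

If the test ignores the first partial quotients, the smoothed point may be replaced by an independent Gauss-distributed one.

\begin{maintheorem}\label{thm:B}
There exist $c,C>0$ such that, for every test $\Phi$ and every $n\ge0$,
$$\left|\E\,\Phi(\omega,T^nX)-\E\,\Phi(\omega,Z)\right|\le C\,R_c(\Phi)\,e^{-cn}.$$
Moreover,
\begin{equation}\label{eq:GK}
\sup_{0\le t\le1}\left|\sigma(T^nx\le t)-\log_2(1+t)\right|\le Ce^{-cn}.
\end{equation}
\end{maintheorem}

Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:comparison}.

\subsubsection{Total-variation and almost-sure laws}

Define the histograms
$$H_N(x):=\bigl(\#\{k\le N:a_k(x)=j\}\bigr)_{j\in\N},\qquad V_M(\omega):=\bigl(\#\{k\le M:\omega_k=i\}\bigr)_{i\in\A},$$
where $k$ runs over positive integers. The symmetric functions of $a_1,\ldots,a_N$ are exactly the functions of $H_N$.

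\begin{maintheorem}\label{thm:C}
As $N\to\infty$,
$$\sup_{M\ge1}\ \sup_A\ \bigl|\Prob\bigl((V_M(\omega),H_N(X))\in A\bigr)-\Prob\bigl((V_M(\omega),H_N(Z))\in A\bigr)\bigr|\longrightarrow0,$$
where $A$ ranges over all sets of pairs of histograms.
\end{maintheorem}

\begin{maintheorem}\label{thm:D}
For each $N\ge1$, let $F_N$ be a symmetric real function of $N$ positive integers. There exists $\ell\in[-\infty,\infty]$ such that
$$\limsup_{N\to\infty}F_N(a_1(x),\ldots,a_N(x))=\ell$$
both for Lebesgue-almost every $x$ and for $\sigma$-almost every $x$. The same is true of the lower limit.
\end{maintheorem}

The method is not confined to symmetric functions. We illustrate this with the denominators of the convergents.

\begin{maintheorem}\label{thm:E}
The law of the iterated logarithm \ref{C5} holds for $\sigma$-almost every $x$, with the same constant $\ell_*$.
\end{maintheorem}

Theorems~\ref{thm:C}--\ref{thm:E} are proved in Section~\ref{sec:laws}. The quantities in \ref{C2}--\ref{C4} are symmetric, and Theorem~\ref{thm:C} applies to Lebesgue measure as well as to $\sigma$ (see Example~\ref{ex:leb}). We therefore obtain the following.

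\begin{corollary}
The statements \ref{C1}--\ref{C5} hold when $x$ has law $\sigma$, with the same normalisations and the same limits.
\end{corollary}

\subsubsection{A local limit theorem}

Let $f:\N\to\Z$ be bounded, and assume that the differences $f(j)-f(j')$ generate $\Z$. Set $S_N:=\sum_{k=1}^Nf(a_k)$ and $m_f:=\int f(a_1)\dd\gamma$. Let $v_f>0$ be the limit of $N^{-1}\operatorname{Var}_\gamma(S_N)$.

\begin{maintheorem}\label{thm:F}
As $N\to\infty$,
$$\sup_{j\in\Z}\left|\sqrt N\,\sigma(S_N=j)-\frac1{\sqrt{2\pi v_f}}\exp\left(-\frac{(j-Nm_f)^2}{2v_fN}\right)\right|\longrightarrow0.$$
\end{maintheorem}

Theorem~\ref{thm:F} is proved in Section~\ref{sec:llt}.

\section{Examples and limitations}\label{sec:examples}

We give three systems satisfying Hypothesis~H and some tests of small rank. We then describe two ways in which Theorem~\ref{thm:A} cannot be strengthened. Nothing in this section is used in the proofs of the theorems.

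\begin{example}[Missing digits]
Let $b\ge2$, let $\A\subset\{0,\ldots,b-1\}$ have at least two elements, and set $\phi_i(s)=(s+i)/b$. Then $\omega$ is the base-$b$ expansion of $X$. The choice $b=3$, $\A=\{0,2\}$ with equal weights gives the Cantor measure.
\end{example}

\begin{example}[Lebesgue measure]\label{ex:leb}
With $b=10$ and all ten digits equally likely, $\sigma$ is Lebesgue measure on $[0,1]$. By Theorem~\ref{thm:C}, the sum of the first $M$ decimal digits and the sum of the first $N$ partial quotients of a random number become independent in total variation as $N\to\infty$, uniformly in $M$.
\end{example}

\begin{example}[Bernoulli convolutions]
The maps $s\mapsto rs\pm1$ are allowed for every $r\in(0,1)$, whether or not their images overlap.
\end{example}

\begin{example}[Tests of small rank]
A product $\prod_{j\le M}g_j(\omega_j)\prod_{k\le N}f_k(a_k)$ of functions bounded by $1$ has all its ranks at most $1$. Next, consider an algorithm which reads $a_1,\ldots,a_N$ once, in order, and then accepts or rejects. If it has at most $Re^{ck}$ memory states after step $k$, then the indicator of acceptance satisfies $R_c\le R$, since each section is determined by the current state.
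\end{example}

\begin{remark}
For the Cantor measure, Theorem~\ref{thm:A} is false with $c=4$, so the permitted growth of the rank is optimal up to the value of $c$. Indeed, let $\Phi_N(x)=1$ if $q_k\le Ke^{2k}$ for all $k\le N$ and some point of the Cantor set shares the partial quotients $a_1,\ldots,a_N$ of $x$. Let $\Phi_N(x)=0$ otherwise. At most $K^2e^{4k}$ words of length $k$ satisfy $q_k\le Ke^{2k}$, so $R_4(\Phi_N)\le K^2$. Since $\pi^2/(12\log2)<2$, Theorem~\ref{thm:E} gives $K$ with $\E\,\Phi_N(X)\ge1/2$ for all $N$. However, $\E\,\Phi_N(X_n)\to0$ as $N\to\infty$, because the Cantor set is closed and Lebesgue-null.
\end{remark}

\begin{remark}
Theorem~\ref{thm:A} also fails if the partial quotients are replaced by the binary digits $x_k$. The function $\mathbf e(3^jx)=\prod_k\mathbf e(3^j2^{-k}x_k)$ is a uniform limit of binary tests of rank one. Its mean under the Cantor measure is non-zero and independent of $j$, whereas $\E\,\mathbf e(3^jX_n)\to0$ as $j\to\infty$.
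\end{remark}

\section{Cylinders and the random walk on lattices}\label{sec:lattices}

In this section we place most of the intervals $\phi_w(J)$ inside continued fraction cylinders of a suitable size. We then show that their positions in these cylinders do not concentrate on small sets.

\subsection{Continued fraction preliminaries}

The facts in this subsection can be found in \cite[Chapters~1--2]{IK}. Let $x$ be irrational, with the convention $(p_{-1},q_{-1})=(1,0)$. For $j,k\ge0$,
\begin{equation}\label{eq:cf}
p_{k-1}q_k-p_kq_{k-1}=(-1)^k,\qquad |q_kx-p_k|<\frac1{q_{k+1}},\qquad q_{j+k}\ge2^{(k-1)/2}q_j .
\end{equation}
The \emph{cylinder} of depth $k$ of $x$ is the open interval with endpoints $p_k/q_k$ and $(p_k+p_{k-1})/(q_k+q_{k-1})$. Its irrational points are those which share $a_0,\ldots,a_k$ with $x$. With $z=T^kx$, we have $x=(p_k+p_{k-1}z)/(q_k+q_{k-1}z)$, or equivalently
\begin{equation}\label{eq:chart}
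q_k(q_kx-p_k)=\frac{\e z}{1+yz},\qquad\text{where }\e:=(-1)^k\text{ and }y:=\frac{q_{k-1}}{q_k}\in[0,1].
\end{equation}

We use two properties of the Gauss measure. The first is bounded distortion: if $E$ depends only on $a_1,\ldots,a_k$ and $E'$ is Borel, then
\begin{equation}\label{eq:distortion}
C^{-1}\gamma(E)\gamma(E')\le\gamma(E\cap T^{-k}E')\le C\gamma(E)\gamma(E').
\end{equation}
The second is L\'evy's theorem: there is $\vartheta\in(0,1)$ such that, for every Lipschitz probability density $h$ on $[0,1]$ and every bounded Borel function $F$,
\begin{equation}\label{eq:levy}
\left|\int_0^1h(x)F(T^nx)\dd x-\int F\dd\gamma\right|\le C\vartheta^n\|h\|_{\Lip}\|F\|_\infty .
\end{equation}

\subsection{The random walk}

Let $\mathcal X:=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure $\vol$. Fix a right-invariant Riemannian metric on $\SL_2(\R)$, and let $B_\rho$ be the open ball of radius $\rho$ about the identity. Near the identity, this metric is comparable to the matrix norm.

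For a word $w$, set
$$g_w:=\begin{pmatrix}r_w^{-1/2}&r_w^{-1/2}b_w\\0&r_w^{1/2}\end{pmatrix},\qquad \Lambda_w:=g_w\Z^2=\left\{\bigl(r_w^{-1/2}(qb_w-p),\,r_w^{1/2}q\bigr):p,q\in\Z\right\}.$$
Since $r_{wi}=r_wr_i$ and $b_{wi}=b_w+r_wb_i$, we have $g_{wi}=g_ig_w$. Thus $(\Lambda_{\omega|m})_{m\ge0}$ is a random walk on $\mathcal X$ started at $\Z^2$.

\begin{theorem}[{\cite[Theorem~C]{BHZ}}]\label{thm:BHZ}
Let $\mu$ be a finitely supported probability measure on the upper triangular matrices in $\SL_2(\R)$ with positive diagonal. Assume that its support is not simultaneously diagonalisable and that $\int\log\|ge_1\|\dd\mu(g)>0$, where $e_1=(1,0)$. Then there are $c_0,C>0$ such that, for all $m\ge1$ and all smooth $f$ on $\mathcal X$,
$$\left|\int f(g\Z^2)\dd\mu^{*m}(g)-\int f\dd\vol\right|\le C\|f\|_{C^1}e^{-c_0m}.$$
Here $\|f\|_{C^1}$ is the sum of the supremum norms of $f$ and of its first Lie derivatives.
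\end{theorem}

The law of $g_{\omega_1}$ satisfies these assumptions. Indeed, $\|g_ie_1\|=r_i^{-1/2}>1$. Moreover, the two eigendirections of $g_i$ are spanned by $e_1$ and $(-s_i,1)$, where $s_i$ is the fixed point of $\phi_i$, and the $s_i$ are not all equal. We only need the following upper bound.

\begin{lemma}\label{lem:sets}
For every $E\subset\mathcal X$, $\rho\in(0,1)$ and $m\ge1$,
$$\Prob(\Lambda_{\omega|m}\in E)\le\vol(B_{2\rho}E)+C\rho^{-1}e^{-c_0m}.$$
\end{lemma}

\begin{proof}
Let $\chi_\rho$ be a smooth probability density on $\SL_2(\R)$, supported in $B_\rho$, whose first derivatives have $L^1$-norm at most $C\rho^{-1}$. The function $f(\Lambda):=\int\chi_\rho(g)\one_{B_\rho E}(g^{-1}\Lambda)\dd g$ is smooth, satisfies $\one_E\le f\le\one_{B_{2\rho}E}$, and has $\|f\|_{C^1}\le C\rho^{-1}$. Apply Theorem~\ref{thm:BHZ} to $f$.
\end{proof}

\subsection{The position of a piece in its cylinder}

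\begin{definition}
Suppose that $\phi_w(J)$ is contained in a cylinder of depth $k$. Its \emph{sign} in that cylinder is $\e:=(-1)^k$, and its \emph{position} is
$$\zeta=(y,\lambda,\tau):=\bigl(q_{k-1}/q_k,\ q_k^2r_w,\ q_k(q_kb_w-p_k)\bigr).$$
\end{definition}

By \eqref{eq:chart}, if $s\in J$ and $\phi_w(s)$ is irrational, then $z=T^k\phi_w(s)$ is determined by
\begin{equation}\label{eq:position}
\lambda s+\tau=\frac{\e z}{1+yz}.
\end{equation}
For $0<\delta<1$, set $\Omega_\delta:=[0,1]\times[\delta^6,1]\times[-1,1]$, equipped with Lebesgue measure.

\begin{proposition}\label{prop:position}
There exist $\delta_0,C_1,C>0$ with the following property. Let $0<\delta\le\delta_0$, $0<\rho\le\delta^{14}$ and $e^{-c_0m}\le\rho^4$. Then there is a set $\mathcal G\subset\A^m$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\Prob(\omega|m\notin\mathcal G)\le C\delta^2$;
\item for each $w\in\mathcal G$, one can choose a cylinder of depth $k_w\le C_1m$ containing $\phi_w(J)$, in which the position $\zeta_w$ of $\phi_w(J)$ belongs to $\Omega_\delta$;
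\item for every Lipschitz function $\Psi:\Omega_\delta\to\mathbb C$,
$$\E\left[\one_{\mathcal G}(\omega|m)\,|\Psi(\zeta_{\omega|m})|\right]\le C\delta^{-36}\|\Psi\|_{L^2(\Omega_\delta)}+2\rho\Lip(\Psi).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the rectangles
$$W_1:=[-2D\delta,2D\delta]^2,\qquad W_2:=[-2D/\delta,2D/\delta]\times[-\delta^3,\delta^3].$$
Let $E$ be the set of lattices with a non-zero vector in $W_1\cup W_2$, and let $\mathcal G:=\{w\in\A^m:\Lambda_w\notin E\}$. The proof has three steps.

\step{1}{We prove \textup{(i)}.}
If $\delta_0$ is small, every element of $B_{2\delta^5}$ maps $W_1\cup W_2$ into $2W_1\cup2W_2$. By Siegel's mean value theorem~\cite{Siegel}, the average number of non-zero lattice vectors in a planar set equals its area. Hence $\vol(B_{2\delta^5}E)\le C\delta^2$. Lemma~\ref{lem:sets} gives
$$\Prob(\omega|m\notin\mathcal G)\le C\delta^2+C\delta^{-5}e^{-c_0m}\le C\delta^2 .$$

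\step{2}{We prove \textup{(ii)}.}
Let $w\in\mathcal G$ and $Q:=r_w^{-1/2}$. Since $(Q,0)\in\Lambda_w$ lies outside $W_2$, we have $\delta Q>1$. Pick an irrational $x\in\phi_w(J)$, and let $k$ be the largest index with $q_k=q_k(x)\le\delta Q$. By \eqref{eq:cf}, $2^{(k-1)/2}\le Q\le r_{\min}^{-m/2}$. Hence $k\le C_1m$ with $C_1:=1+\log_2(1/r_{\min})$.

The endpoints of the cylinder of depth $k$ of $x$ are rationals $p/q$ with $1\le q\le2\delta Q$. If one of them belonged to $\phi_w(J)$, we would have $|b_w-p/q|\le DQ^{-2}$. The vector $(Q(qb_w-p),q/Q)$ of $\Lambda_w$ would then lie in $W_1$, which is excluded. The cylinder therefore contains $\phi_w(J)$. In particular it contains $b_w$, so $|\tau|\le1$.

Since $q_{k+1}>\delta Q$, \eqref{eq:cf} gives
$$Q|q_kb_w-p_k|\le Q|q_kx-p_k|+Qq_k|x-b_w|\le\delta^{-1}+D\delta\le2D/\delta .$$
As $\Lambda_w$ has no non-zero vector in $W_2$, it follows that $q_k/Q>\delta^3$. Hence $\lambda=(q_k/Q)^2\in[\delta^6,1]$.

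\step{3}{We prove \textup{(iii)}.}
The pairs $(p_k,q_k)$ and $(\e p_{k-1},\e q_{k-1})$ form a basis of $\Z^2$. By \eqref{eq:cf}, $q_k(q_{k-1}b_w-p_{k-1})=y\tau-\e$. Consequently,
$$\Lambda_w=\mathsf M_\e(\zeta_w)\Z^2,\qquad\text{where }\ \mathsf M_\e(y,\lambda,\tau):=\lambda^{-1/2}\begin{pmatrix}\tau&\e y\tau-1\\ \lambda&\e y\lambda\end{pmatrix}\in\SL_2(\R).$$
On $\Omega_\delta$, the entries of $\mathsf M_\e$ and of its inverse are $\mathcal O(\delta^{-3})$, and their first partial derivatives are $\mathcal O(\delta^{-9})$.

Partition $\Omega_\delta$ into boxes with sides between $\rho/2$ and $\rho$. If $\zeta$ and $\zeta'$ lie in the same box $S$, then
$$\left\|\mathsf M_\e(\zeta)\mathsf M_\e(\zeta')^{-1}-\mathrm{Id}\right\|\le C\delta^{-12}\rho\le C\delta^2 .$$
For small $\delta_0$, the condition $\zeta_w\in S$ thus confines $\Lambda_w$ to two balls of radius $C\delta^{-12}\rho$ in $\mathcal X$, one for each sign. A ball of radius $t\le1$ in $\mathcal X$ has volume at most $Ct^3$. Lemma~\ref{lem:sets} yields
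$$\Prob(\omega|m\in\mathcal G,\ \zeta_{\omega|m}\in S)\le C\delta^{-36}\rho^3+C\rho^{-1}e^{-c_0m}\le C\delta^{-36}|S|,$$
where $|S|$ is the volume of $S$. On $S$ we have $|\Psi|\le|S|^{-1}\int_S|\Psi|+2\rho\Lip(\Psi)$. Summing over the boxes and applying the Cauchy--Schwarz inequality proves (iii).
\end{proof}

\section{Smoothing estimates}\label{sec:smoothing}

We now show that a fixed bounded function, however irregular, can hardly distinguish $X_{L+1}$ from $X_L$ after a typical dilation and translation. The only information about $\sigma$ that we use is \eqref{eq:frostman}. Set $\beta:=\frac\alpha4\log(1/r_{\max})>0$.

\begin{lemma}\label{lem:fourier}
For every $L\ge0$, every $\xi\in\R$ and every square-integrable function $g$ of $\omega$,
$$\int_0^1\Bigl|\E\bigl[g(\omega)\bigl(\mathbf e(\lambda\xi X_{L+1})-\mathbf e(\lambda\xi X_L)\bigr)\bigr]\Bigr|^2\dd\lambda\le Ce^{-2\beta L}\,\E|g|^2 .$$
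\end{lemma}

\begin{proof}
Let $t:=r_{\max}^{L/2}$, so that $t^\alpha=e^{-2\beta L}$. The points $X$, $X_L$ and $X_{L+1}$ are within $2Dt^2$ of each other.

If $|\xi|\le1/t$, the two exponentials differ by at most $4\pi Dt$. The integral is then at most $Ct^2\,\E|g|^2\le Ct^\alpha\,\E|g|^2$.

Suppose that $|\xi|>1/t$. We bound the two terms separately, so let $Y$ be either $X_L$ or $X_{L+1}$. Let $(g',X',Y')$ be an independent copy of $(g,X,Y)$. The function $\psi(\lambda):=\bigl(\sin(\pi\lambda/2)/(\pi\lambda/2)\bigr)^2$ is at least $4/\pi^2$ on $[0,1]$, and $\int_\R\psi(\lambda)\mathbf e(\lambda u)\dd\lambda=2(1-2|u|)_+$. Expanding the square gives
\begin{align*}
\int_\R\psi(\lambda)\bigl|\E[g\,\mathbf e(\lambda\xi Y)]\bigr|^2\dd\lambda
&\le2\,\E\left[|g||g'|\one_{\{|Y-Y'|\le t\}}\right]\\
&\le2\,\E\left[|g|^2\one_{\{|X-X'|\le(4D+1)t\}}\right]\le Ct^\alpha\,\E|g|^2 .
\end{align*}
The second inequality uses $2|g||g'|\le|g|^2+|g'|^2$ and symmetry. The third is \eqref{eq:frostman}, applied to $X'$.
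\end{proof}

Let $f$ be a test, $\e\in\{-1,1\}$ and $y\in[0,1]$. In view of \eqref{eq:position}, define
$$f^{\e,y}(\omega,u):=\begin{cases}f(\omega,z),&\text{if }u=\e z/(1+yz)\text{ for an irrational }z\in(0,1),\\0,&\text{otherwise.}\end{cases}$$
For $L\ge0$, $\lambda>0$ and $\tau\in\R$, set
$$\Psi_{f,L}^\e(y,\lambda,\tau):=\E\left[f^{\e,y}(\omega,\lambda X_{L+1}+\tau)-f^{\e,y}(\omega,\lambda X_L+\tau)\right].$$
This expression is linear in $f$.

\begin{lemma}\label{lem:Psi}
For every test $f$, every $L\ge0$, every $\delta\in(0,1)$ and both signs $\e$,
$$\|\Psi^\e_{f,L}\|_{L^2(\Omega_\delta)}\le Ce^{-\beta L}\qquad\text{and}\qquad\Lip\bigl(\Psi^\e_{f,L}|_{\Omega_\delta}\bigr)\le C\delta^{-12}r_{\min}^{-2L}.$$
\end{lemma}

\begin{proof}
Fix $y$, and let $g_\xi(\omega):=\int f^{\e,y}(\omega,u)\mathbf e(-\xi u)\dd u$. The function $f^{\e,y}(\omega,\cdot)$ is bounded by $1$ and vanishes outside an interval of length $1$. By Plancherel's theorem, $\int_\R\E|g_\xi|^2\dd\xi\le1$. The Fourier transform of $\Psi^\e_{f,L}(y,\lambda,\cdot)$ at $\xi$ equals
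$$\E\bigl[g_\xi(\omega)\bigl(\mathbf e(\lambda\xi X_{L+1})-\mathbf e(\lambda\xi X_L)\bigr)\bigr].$$
Plancherel's theorem and Lemma~\ref{lem:fourier} therefore give
$$\int_0^1\int_\R|\Psi^\e_{f,L}(y,\lambda,\tau)|^2\dd\tau\dd\lambda\le Ce^{-2\beta L}\int_\R\E|g_\xi|^2\dd\xi\le Ce^{-2\beta L}.$$
Integrating over $y\in[0,1]$ proves the first bound.

For the second, let $\nu_\omega$ be the conditional density of $X_{L+1}$ given $\omega$, minus that of $X_L$. It is smooth and supported in $J$, and $\|\nu_\omega\|_\infty+\|\nu_\omega'\|_\infty\le Cr_{\min}^{-2L}$. A change of variables gives
$$\Psi^\e_{f,L}(y,\lambda,\tau)=\E\int_0^1f(\omega,z)\,\frac{\nu_\omega(s)}{\lambda(1+yz)^2}\dd z,\qquad\text{where } s:=\frac1\lambda\left(\frac{\e z}{1+yz}-\tau\right).$$
The parameters no longer appear in $f$. Where $s\in J$, its partial derivatives with respect to $y$, $\lambda$ and $\tau$ are at most $D/\lambda$ in absolute value. Hence the gradient of $\Psi^\e_{f,L}$ on $\Omega_\delta$ is bounded by $C\lambda^{-2}r_{\min}^{-2L}$, and $\lambda\ge\delta^6$.
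\end{proof}

\section{The comparison principle and the Gauss--Kuzmin--L\'evy theorem}\label{sec:comparison}

We pass from $X_n$ to $X$ one generation at a time. Each increment is an average of values $\Psi^\e_{f,L}(\zeta)$, where both the section $f$ and the position $\zeta$ depend on the first letters of $\omega$. The rank bound lets us replace $f$ by members of a short deterministic list, by means of the following standard fact.

\begin{lemma}\label{lem:basis}
Let $\mathcal F$ be a uniformly bounded family of functions which spans a space of finite dimension $R\ge1$. There exist $f_1,\ldots,f_R\in\mathcal F$ such that every $f\in\mathcal F$ equals $\sum_it_if_i$ with all $|t_i|\le2$.
\end{lemma}

\begin{proof}
Fix a determinant function on the span. Its modulus is bounded on $\mathcal F^R$. Choose $(f_1,\ldots,f_R)$ at which the modulus is at least half of its supremum, and apply Cramer's rule.
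\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume that $\Phi\ne0$ and that all its ranks are finite. Write $I_n:=\E\,\Phi(\omega,X_n)$. We proceed in four steps.

\step{1}{We choose the parameters.}
Set $B:=14\beta/38+2\log(1/r_{\min})$ and $\eta:=\min\{1/2,c_0/(8B)\}$. Given $n$, define
$$L:=\lfloor\eta n\rfloor,\qquad m:=n-L,\qquad\delta:=e^{-\beta L/38},\qquad\rho:=\delta^{14}r_{\min}^{2L}=e^{-BL}.$$
Then $\rho\le\delta^{14}$. Moreover $4BL\le c_0n/2\le c_0m$, so that $e^{-c_0m}\le\rho^4$. There is $n_0$, independent of $\Phi$, such that $\delta\le\delta_0$ for all $n\ge n_0$.

For $n\ge n_0$, let $\mathcal G$ be given by Proposition~\ref{prop:position}. By part (iii) of that proposition and Lemma~\ref{lem:Psi}, every test $f$ and both signs $\e$ satisfy
\begin{equation}\label{eq:onetest}
\E\left[\one_{\mathcal G}(\omega|m)\,|\Psi^\e_{f,L}(\zeta_{\omega|m})|\right]\le C\delta^{-36}e^{-\beta L}+C\rho\,\delta^{-12}r_{\min}^{-2L}\le C\delta^2 .
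\end{equation}

\step{2}{We express the increment $I_{n+1}-I_n$ in terms of positions.}
Condition on $\omega|m=w$, and write $\omega=w\omega'$. Then $(\omega',U)$ has the unconditional law of $(\omega,U)$. Furthermore, $X_{m+j}=\phi_w(X_j')$, where $X_j':=\phi_{\omega'|j}(U)\in J$.

Suppose that $w\in\mathcal G$. Let $a(w)\in\N^{k_w}$ be the word of partial quotients of the chosen cylinder, let $\e_w$ be its sign, and write $\zeta_w=(y,\lambda,\tau)$. Set $f_w:=\Phi_{w,a(w)}$. By \eqref{eq:position}, almost surely,
$$\Phi(\omega,X_{m+j})=f_w\bigl(\omega',T^{k_w}\phi_w(X_j')\bigr)=f_w^{\e_w,y}(\omega',\lambda X_j'+\tau).$$
Taking $j=L+1$ and $j=L$, we obtain
\begin{equation}\label{eq:increment}
\E\bigl[\Phi(\omega,X_{n+1})-\Phi(\omega,X_n)\bigm|\omega|m=w\bigr]=\Psi^{\e_w}_{f_w,L}(\zeta_w).
\end{equation}
For $w\notin\mathcal G$, the left-hand side has modulus at most $2$.

\step{3}{We show that, for $n\ge n_0$,}
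\begin{equation}\label{eq:step3}
|I_{n+1}-I_n|\le C\delta^2\Bigl(1+\sum_{0\le k\le C_1m}\rk_{m,k}\Phi\Bigr).
\end{equation}
For each $k\le C_1m$, apply Lemma~\ref{lem:basis} to the family $\{\Phi_{w,a}:w\in\A^m,\ a\in\N^k\}$. Let $\mathcal B$ be the union of the resulting bases. It is a deterministic set of at most $\sum_{k\le C_1m}\rk_{m,k}\Phi$ tests. By linearity, for every $w\in\mathcal G$,
$$|\Psi^{\e_w}_{f_w,L}(\zeta_w)|\le2\sum_{f\in\mathcal B}\ \sum_{\e=\pm1}|\Psi^\e_{f,L}(\zeta_w)| .$$
We average \eqref{eq:increment} over $w$. The bound \eqref{eq:onetest} and Proposition~\ref{prop:position}(i) then give \eqref{eq:step3}.

\step{4}{We sum the increments.}
We have $\delta^2\le Ce^{-c_1n}$ with $c_1:=\beta\eta/19$. Set $c:=c_1/(C_1+3)$. Each rank in \eqref{eq:step3} is at most $R_c(\Phi)e^{c(C_1+1)n}$. Since $R_c(\Phi)\ge1$, it follows that
$$|I_{n+1}-I_n|\le C(n+1)R_c(\Phi)e^{-2cn}\le CR_c(\Phi)e^{-cn}.$$
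After enlarging $C$, this also holds for $n<n_0$.

Finally, $X_n\to X$, and all these points are almost surely irrational. Any given finite set of partial quotients is constant on the irrationals close to $X$. Hence $\Phi(\omega,X_n)\to\Phi(\omega,X)$ almost surely, and $I_n\to\E\,\Phi(\omega,X)$. Summing the increments from $n$ onwards proves the theorem.
\end{proof}

We shall use the following observation twice. Conditionally on $\omega$, the fractional part of $X_l$ has a density $h_{\omega|l}$ on $[0,1]$ which depends only on $\omega|l$. It is a sum of at most $2D+2$ translates of a rescaled copy of the density of $U$, so
\begin{equation}\label{eq:density}
\|h_{\omega|l}\|_{\Lip}\le Cr_{\min}^{-2l}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $c_A$ be the exponent in Theorem~\ref{thm:A}, and set $\Phi^{(n)}(\omega,x):=\Phi(\omega,T^nx)$. Since $\rk_{m,k}\Phi^{(n)}=\rk_{m,(k-n)_+}\Phi$, we have $R_{c_A}(\Phi^{(n)})\le R_{c_A}(\Phi)$. We apply Theorem~\ref{thm:A} to replace $X$ by $X_l$. We then apply \eqref{eq:levy} and \eqref{eq:density} conditionally on $\omega$. This gives, for every $l\ge0$,
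$$\left|\E\,\Phi(\omega,T^nX)-\E\,\Phi(\omega,Z)\right|\le CR_{c_A}(\Phi)e^{-c_Al}+C\vartheta^nr_{\min}^{-2l}.$$
Choose $l=\lfloor\eta'n\rfloor$, where $r_{\min}^{2\eta'}=\vartheta^{1/2}$. The first assertion follows with $c:=\min\{c_A,c_A\eta',\frac12\log(1/\vartheta)\}$.

For rational $t\in[0,1]$, the function $z\mapsto\one_{\{z\le t\}}$ on the irrationals of $(0,1)$ depends on finitely many partial quotients, so it is a test. At most one cylinder of each depth contains $t$, and the sections corresponding to all the other cylinders are constant. Hence all ranks are at most $2$. This proves \eqref{eq:GK} for rational $t$, and monotonicity extends it to all $t$.
\end{proof}

\section{Total-variation and almost-sure laws}\label{sec:laws}

Theorem~\ref{thm:A} does not apply directly to functions of $H_N$, since $H_k$ takes infinitely many values. We first remove a set of small measure, outside which it takes only $e^{o(k)}$ values. We then compare $X_n$ with $Z$ by means of a zero--one law.

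\subsection{Truncation}

For $K\ge1$, define the finite sets of words
$$\Sigma_{K,N}:=\Bigl\{a\in\N^N:\ \sum_{j=1}^k\sqrt{a_j}\le Kk^{5/4}\text{ for all }k\le N\Bigr\}.$$
Let $\Sigma_K$ be the set of $x$ such that $(a_1,\ldots,a_N)\in\Sigma_{K,N}$ for every $N$.

\begin{lemma}\label{lem:truncation}
We have $\sigma(\Sigma_K)\to1$ as $K\to\infty$. Moreover, $H_k$ takes at most $\exp(4K^{2/3}k^{5/6})$ values on $\Sigma_{K,k}$.
\end{lemma}

\begin{proof}
For $j,t\in\N$, the event $\{a_j\ge t\}$ equals $\{T^{j-1}x\le1/t\}$. By \eqref{eq:GK}, its measure is at most $C/t+Ce^{-cj}$. The Borel--Cantelli lemma shows that, $\sigma$-almost surely, $a_j<j^2$ for all large $j$. Furthermore,
$$\int\sqrt{\min\{a_j,j^2\}}\dd\sigma\le\sum_{t\le j^2}t^{-1/2}\sigma(a_j\ge t)\le C .$$
Hence $\sum_jj^{-5/4}\sqrt{a_j}$ is finite $\sigma$-almost surely. If this series is at most $K$, then $x\in\Sigma_K$. This proves the first assertion.

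For $u,s>0$, the number of finite multisets of positive integers whose square roots sum to at most $s$ is bounded by $e^{us}\prod_{j\ge1}(1-e^{-u\sqrt j})^{-1}$. The logarithm of the product equals
$$\sum_{l\ge1}\frac1l\sum_{j\ge1}e^{-lu\sqrt j}\le\sum_{l\ge1}\frac1l\int_0^\infty e^{-lu\sqrt x}\dd x=\sum_{l\ge1}\frac2{l^3u^2}\le\frac3{u^2}.$$
Taking $s=Kk^{5/4}$ and $u=s^{-1/3}$ gives the second assertion.
\end{proof}

\begin{definition}
A sequence $(s_k)_{k\ge1}$ of functions $s_k=s_k(a_1,\ldots,a_k)$ is a \emph{summary} if:
\begin{enumerate}[label=(\roman*)]
\item for each $k$, the value of $s_{k+1}$ is determined by those of $s_k$ and $a_{k+1}$;
\item for each $K$, the number of values of $s_k$ on $\Sigma_{K,k}$ is $e^{o(k)}$.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:truncation}, the histograms $(H_k)$ form a summary.

\begin{proposition}\label{prop:summary}
Let $(s_k)$ be a summary. Let $\mathcal T$ be the family of indicators of the events
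$$\{(V_M,s_N)\in A\}\qquad\text{and}\qquad\{s_l\in A_l\text{ for some }l\le N\},$$
where $M,N\ge1$ and the sets $A,A_1,\ldots,A_N$ are arbitrary.
\begin{enumerate}[label=(\roman*)]
\item We have $\Delta_n:=\sup_{\Phi\in\mathcal T}|\E\,\Phi(\omega,X)-\E\,\Phi(\omega,X_n)|\to0$ as $n\to\infty$.
\item If $E=\{s_l\in A_l\text{ for infinitely many }l\}$ satisfies $\gamma(E)\in\{0,1\}$, then $\sigma(E)=\gamma(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $K$. Let $\Phi\in\mathcal T$, and let $\chi$ be the indicator of $\{(a_1,\ldots,a_N)\in\Sigma_{K,N}\}$. Consider the section of $\chi\Phi$ at $(w,a)\in\A^m\times\N^k$, and put $k':=\min\{k,N\}$. This section vanishes unless $(a_1,\ldots,a_{k'})\in\Sigma_{K,k'}$. In that case it is determined by:
\begin{itemize}
\item the histogram $H_{k'}(a)$, which determines $\sum_{j\le k'}\sqrt{a_j}$ and hence the section of $\chi$;
\item the value $s_{k'}(a)$;
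\item for an event of the first kind, the histogram $V_{\min\{m,M\}}(w)$;
\item for an event of the second kind, whether $s_l(a)\in A_l$ for some $l\le k'$.
\end{itemize}
For $k'=0$ the first two items are void. It follows that $\rk_{m,k}(\chi\Phi)\le2(m+1)^{\#\A}e^{o(k)}$, where the term $o(k)$ depends only on $K$ and on the summary. Therefore $R_c(\chi\Phi)\le C_K$, with $C_K$ independent of $\Phi$. Likewise, $R_c(\chi)\le C_K$.

Theorem~\ref{thm:A}, applied to $\chi$, gives
$$1-\E\,\chi(X_n)\le1-\sigma(\Sigma_K)+CC_Ke^{-cn}.$$
Applying it also to $\chi\Phi$, and using $|\Phi-\chi\Phi|\le1-\chi$, we obtain
$$\Delta_n\le2\bigl(1-\sigma(\Sigma_K)\bigr)+2CC_Ke^{-cn}.$$
Letting $n\to\infty$ and then $K\to\infty$ proves (i).

For (ii), note that the indicator of $\bigcup_{N'\le l\le N}\{s_l\in A_l\}$ belongs to $\mathcal T$. Letting $N\to\infty$ and then $N'\to\infty$ gives $|\sigma(E)-\Prob(X_n\in E)|\le\Delta_n$. The law of $X_n$ is absolutely continuous and $\gamma(E)\in\{0,1\}$, so $\Prob(X_n\in E)=\gamma(E)$. Now apply (i).
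\end{proof}

\subsection{Symmetric functions}

Let $\mathcal E_N$ be the $\sigma$-algebra of Borel sets invariant under all permutations of $a_1,\ldots,a_N$, and let $\mathcal E:=\bigcap_N\mathcal E_N$. The next lemma is the Hewitt--Savage law~\cite{HeSa} for the Gauss measure. Results of this type are known in much greater generality~\cite{PeSc,ANS}; we include the short argument.

\begin{lemma}\label{lem:HS}
Every $E\in\mathcal E$ has $\gamma(E)\in\{0,1\}$. Consequently, every probability measure $\nu\ll\gamma$ satisfies
$$\sup_{E\in\mathcal E_N}|\nu(E)-\gamma(E)|\xrightarrow{N\to\infty}0 .$$
\end{lemma}

\begin{proof}
Let $E\in\mathcal E$. Choose sets $E_n$, depending only on $a_1,\ldots,a_n$, with $\gamma(E\triangle E_n)\to0$. Let $\iota_n$ exchange the blocks $(a_1,\ldots,a_n)$ and $(a_{n+1},\ldots,a_{2n})$. By \eqref{eq:distortion}, $\gamma(\iota_nE')\le C\gamma(E')$ for all Borel sets $E'$, with $C$ independent of $n$. Since $\iota_nE=E$ and $\iota_nE_n=T^{-n}E_n$, we get $\gamma(E\triangle T^{-n}E_n)\to0$. Using \eqref{eq:distortion} again,
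$$\gamma(E_n)\bigl(1-\gamma(E_n)\bigr)\le C\gamma(E_n\setminus T^{-n}E_n)\longrightarrow0 .$$
Thus $\gamma(E)\in\{0,1\}$.

Let $h:=\mathrm d\nu/\mathrm d\gamma$. The supremum in the statement is at most $\|\E_\gamma[h\mid\mathcal E_N]-1\|_{L^1(\gamma)}$. This tends to zero by the reverse martingale convergence theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix $n$. Conditionally on $\omega$, the fractional part of $X_n$ has one of finitely many absolutely continuous laws $\nu_w$, $w\in\A^n$. For fixed $\omega$, the set $\{x:(V_M(\omega),H_N(x))\in A\}$ belongs to $\mathcal E_N$. The quantity in the theorem is therefore at most
$$\Delta_n+\max_{w\in\A^n}\ \sup_{E\in\mathcal E_N}|\nu_w(E)-\gamma(E)|,$$
where $\Delta_n$ refers to the summary $(H_k)$. By Lemma~\ref{lem:HS}, the second term tends to zero as $N\to\infty$. We then let $n\to\infty$ and use Proposition~\ref{prop:summary}(i).
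\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The function $\limsup_NF_N$ is $\mathcal E$-measurable. By Lemma~\ref{lem:HS}, it equals a constant $\ell$ for $\gamma$-almost every $x$, and hence for Lebesgue-almost every $x$. For rational $t\ne\ell$, the event $\{F_N>t\text{ for infinitely many }N\}$ has Gauss measure $1$ if $t<\ell$, and $0$ if $t>\ell$. Since $F_N$ is a function of $H_N$, Proposition~\ref{prop:summary}(ii) shows that this event has the same measure under $\sigma$. Hence $\limsup_NF_N=\ell$ holds $\sigma$-almost surely. For the lower limit, replace $F_N$ by $-F_N$.
\end{proof}

\subsection{Denominators of the convergents}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
We construct a summary which determines $\log q_N$ up to a bounded error. Let $y_k:=q_{k-1}/q_k$. Then
$$y_0=0,\qquad y_k=\frac1{a_k+y_{k-1}},\qquad\log q_N=\sum_{k=1}^N\log(a_k+y_{k-1}).$$
Let $\lfloor\cdot\rfloor_k$ denote rounding down to a multiple of $k^{-2}$. Starting from $\tilde y_0=P_0=0$, define
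$$\tilde y_k:=\left\lfloor\frac1{a_k+\tilde y_{k-1}}\right\rfloor_k,\qquad P_k:=\bigl\lfloor P_{k-1}+\log(a_k+\tilde y_{k-1})\bigr\rfloor_k .$$
We have $0\le\tilde y_k\le1$ and $0\le P_k\le\sum_{j\le k}\log(1+a_j)\le\sum_{j\le k}\sqrt{a_j}$. Thus $s_k:=(\tilde y_k,P_k)$ takes polynomially many values on $\Sigma_{K,k}$, and $(s_k)$ is a summary.

The recursions give $|y_k-\tilde y_k|\le y_k|y_{k-1}-\tilde y_{k-1}|+k^{-2}$. By induction and \eqref{eq:cf},
$$|y_k-\tilde y_k|\le\sum_{j=1}^kj^{-2}\frac{q_j}{q_k}\le\sum_{j=1}^kj^{-2}2^{-(k-j-1)/2},$$
which is summable in $k$. The map $y\mapsto\log(a+y)$ is $1$-Lipschitz on $[0,1]$. Hence $|P_N-\log q_N|$ is bounded by an absolute constant.

It follows that $\log q_N$ may be replaced by $P_N$ in \ref{C5}, for every irrational $x$. For rational $t\ne\ell_*$, consider the event
$$\Bigl\{\bigl|P_N-\tfrac{\pi^2}{12\log2}N\bigr|>t\sqrt{N\log\log N}\ \text{ for infinitely many }N\Bigr\}.$$
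By~\cite{PS}, its Gauss measure is $1$ if $t<\ell_*$ and $0$ if $t>\ell_*$. Proposition~\ref{prop:summary}(ii) gives the same values under $\sigma$, which proves the theorem.
\end{proof}

\section{A local limit theorem}\label{sec:llt}

The characteristic function of $S_N$ is the mean of a test of rank one. Theorem~\ref{thm:A} therefore gives access to the classical spectral estimates, which we now recall. In this section, constants may also depend on $f$.

For $\theta\in\R$ and $h$ Lipschitz on $[0,1]$, set
$$\mathcal L_\theta h(z):=\sum_{j\ge1}\frac{e^{i\theta f(j)}}{(j+z)^2}\,h\Bigl(\frac1{j+z}\Bigr),\qquad\text{so that}\qquad\int_0^1h\,e^{i\theta S_N}\dd x=\int_0^1\mathcal L_\theta^Nh\dd x .$$

\begin{theorem}[{see \cite{AD,HH,IK}}]\label{thm:classical}
Let $f$ be as in Theorem~\ref{thm:F}. Under $\gamma$, the variable $(S_N-Nm_f)/\sqrt N$ converges in distribution to $\mathcal N(0,v_f)$, and $v_f>0$. There exist $c_2,C>0$ such that, for all $|\theta|\le\pi$ and $k\ge0$,
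$$\|\mathcal L_\theta^kh\|_{\Lip}\le C2^{-k}\|h\|_{\Lip}+C\|h\|_{L^1}\qquad\text{and}\qquad\|\mathcal L_\theta^kh\|_{\Lip}\le Ce^{-c_2\theta^2k}\|h\|_{\Lip}.$$
\end{theorem}

These are the Doeblin--Fortet inequality and the Nagaev--Guivarc'h estimate for the Gauss map. The latter requires that $e^{i\theta f(a_1)}$ is not cohomologous to a constant for $0<|\theta|\le\pi$. This holds here. Indeed, evaluating a cohomological equation at the fixed points $[j,j,\ldots]$ of $T$ would make $e^{i\theta f(j)}$ independent of $j$, whereas the differences of the values of $f$ generate $\Z$. The same argument gives $v_f>0$.

\begin{proof}[Proof of Theorem~\ref{thm:F}]
Let $c$ be as in Theorem~\ref{thm:A}, and take $n:=\lceil c^{-1}\log N\rceil$. All sections of $e^{i\theta S_N}$ at a given depth are proportional, so $R_c(e^{i\theta S_N})=1$. If $h$ denotes the density of the fractional part of $X_n$, Theorem~\ref{thm:A} gives
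$$\left|\int e^{i\theta S_N}\dd\sigma-\int_0^1\mathcal L_\theta^Nh\dd x\right|\le\frac CN .$$
By \eqref{eq:density}, $\|h\|_{\Lip}\le CN^{C}$, while $\|h\|_{L^1}=1$. The first inequality of Theorem~\ref{thm:classical} gives $\|\mathcal L_\theta^{\lfloor N/2\rfloor}h\|_{\Lip}\le C$. Applying the second to the remaining iterates, we obtain
\begin{equation}\label{eq:charbound}
\left|\int e^{i\theta S_N}\dd\sigma\right|\le Ce^{-c_2\theta^2N/2}+\frac CN\qquad\text{for all }|\theta|\le\pi .
\end{equation}

Let $\varphi_N$ be the characteristic function of $(S_N-Nm_f)/\sqrt N$ under $\sigma$. By Fourier inversion, the supremum in Theorem~\ref{thm:F} is at most
$$\frac1{2\pi}\int_\R\left|\varphi_N(t)\one_{\{|t|\le\pi\sqrt N\}}-e^{-v_ft^2/2}\right|\dd t .$$
Since $S_N$ is a function of $H_N$, Theorems~\ref{thm:C} and~\ref{thm:classical} give $\varphi_N(t)\to e^{-v_ft^2/2}$ for every $t$. Hence, for fixed $t_0>0$, the integral over $|t|\le t_0$ tends to zero. By \eqref{eq:charbound}, the integral over $|t|>t_0$ is at most
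$$C\int_{t_0}^\infty\bigl(e^{-c_2t^2/2}+e^{-v_ft^2/2}\bigr)\dd t+\frac C{\sqrt N}.$$
Letting $N\to\infty$ and then $t_0\to\infty$ completes the proof.
\end{proof}

\end{document}
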